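\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,stmaryrd,mathpartir,url}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{rul}{Rule}

\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Circ}{\mathbb{S}^1}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\bool}{\s{bool}}
\newcommand{\nat}{\s{nat}}
\newcommand{\Path}{\s{Path}}
\newcommand{\hcom}{\s{hcom}}
\newcommand{\coe}{\s{coe}}
\newcommand{\com}{\s{com}}
\newcommand{\Tm}{\s{Tm}\,}
\newcommand{\Tot}{\s{Tot}\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rs}{\rightsquigarrow}
\newcommand{\tu}{\hookrightarrow}
\newcommand{\tr}[1]{\lVert #1\rVert}
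\newcommand{\sem}[1]{\llbracket #1\rrbracket}
\newcommand{\bu}{^{\bullet}}

\title{Computational Higher Type Theory\\ with Propositional Resizing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Angiuli, Favonia, and Harper proved canonicity for a cubical type theory with
univalent universes and exact equality. We prove canonicity after adding
\emph{propositional resizing}, and thereby give that axiom a computational
interpretation. Every proposition, of any level, is equivalent to a strict
proposition in an impredicative univalent universe. Every closed boolean term
translates to an untyped program that evaluates to true or false, and the term is
derivably equal to that value. We also show that resizing cannot be made exact:
Voevodsky's resizing rule produces a closed boolean that diverges.
\end{abstract}

\section{Introduction}

Angiuli, Favonia, and Harper \cite{afh} justify a cubical type theory with
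univalent Kan universes, pretype universes, exact equality, and a circle, in
which closed booleans evaluate to $\s{true}$ or $\s{false}$. That theory is
predicative. We study a theory $\T$, specified in Section~\ref{sec:rules}, which
contains their typed rules and two further ingredients:
\begin{enumerate}
\item a univalent universe $\U_*\in\U_0$, closed under products indexed by
arbitrary Kan types; and
\item resizing: every proposition in every Kan universe $\U_i$ is equivalent to a
type in $\U_*$ whose elements are all exactly equal.
\end{enumerate}

\begin{theorem}[Canonicity]\label{thm:main}
There is a syntax-directed translation $M\mapsto|M|$ of closed terms of $\T$ into
untyped programs with the following property. If $M\in\bool$, then for some
$b\in\{\s{true},\s{false}\}$,
\begin{enumerate}
\item $|M|\Downarrow b$, and
\item $M\doteq b\in\bool$ is derivable in $\T$.
\end{enumerate}
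\end{theorem}

The metatheory is ZFC with countably many inaccessible cardinals. Choice is used
to prove the programs correct, but the programs themselves use no oracle.

\paragraph{Propositional resizing}

Resizing is due to Voevodsky \cite{vv}; the axiom appears in \cite[\S3.5]{hott}.
Canonicity for cubical type theory has been extended to higher inductive types
\cite{ch}, to homotopy canonicity \cite{chs}, and to normalization \cite{sa}, in
each case for a predicative theory. Finding a computational interpretation of
resizing is recorded as an open problem in \cite[\S2.13.2]{tosun}. Uemura
\cite{uemura} builds an impredicative univalent universe in cubical assemblies
and shows that resizing into it fails. Swan \cite{swan} obtains resizing for
$\neg\neg$-stable propositions.

Other realizability models with resizing restrict the homotopy dimension. Van den
Berg \cite{berg} works in low dimensions. Following Awodey and Emmenegger
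\cite{ae} and announced work of Anel, Awodey, and Barton, Maruyama
\cite{maruyama} constructs an $\infty$-category over assemblies with a subobject
classifier and univalent universes, each of which classifies types of bounded
truncation level. Our universes have no such bound, and our model satisfies the
strict equations of a cubical type theory with exact equality.

\paragraph{Terms and programs}

In \cite{afh} a term is run as it stands, whereas we translate it first.
Accordingly, $\T$ has typed reduction equations where \cite{afh} has two untyped
computation rules. We also let dimensions form a Boolean algebra. One might hope
to avoid the translation by giving a resized proposition the same elements as the
original. This is impossible. Let $\s{Contr}:=(X{:}\U_0)\times\s{isContr}(X)$,
which is a proposition in $\U_1$.

\begin{theorem}[No exact resizing]\label{thm:nogo}
Extend the language of \cite{afh} in any way that retains its reduction rules and
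determinacy. Assume the rules of \cite[\S6]{afh}, and closed terms $R\in\U_0$,
$\s{in}\in\s{Contr}\to R$, and $\s{out}\in R\to\s{Contr}$ with
$c{:}\s{Contr}\gg\s{out}(\s{in}\,c)\doteq c\in\s{Contr}$. Then some closed term of
type $\bool$ diverges.
\end{theorem}

Thus no cubical type system in the sense of \cite{afh} validates those rules
together with Voevodsky's rule that every proposition is itself an element of
$\U_0$.

\paragraph{Sheaves}

We resize a proposition by merging its points into one, which inherits all of
their realizers. There are two obstacles to recovering an element from a
realizer. A choice of points need not extend to higher cubes, and different
realizers of one input may lead to different choices. We remove each obstacle by
a condition on types.

The first condition adapts Sattler's semisimplicial modality
\cite{sattler,coquand} from finite posets to finite sets. The idea that it
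reduces the truth of a proposition to its points is his, and our closure
arguments for it follow Coquand, Ruch, and Sattler \cite{crs}. The second
condition is nullity for a family of propositions \cite{rss}, a device that Swan
and Uemura \cite{su} use to force Church's thesis. We observe that, given the
first condition, one small family suffices for propositions of all sizes. Part
(2) of Theorem~\ref{thm:main} follows by gluing the syntax to the resulting model,
in the manner of \cite{chs,khs}.

\paragraph{Choice and Church's thesis}

The model also validates dependent choice and Markov's principle and, over
Kleene's first algebra, Church's thesis. Swan and Uemura \cite{su} left open how
to add countable choice to their model of the latter two principles.

\section{Programming language}

Our programs are the closed terms of \cite[\S2]{afh} that use only functions,
pairs, booleans, and natural numbers, with the deterministic operational semantics
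given there. Let $\A$ be the set of programs modulo the congruence generated by
reduction. By confluence and standardization, a program congruent to $\s{true}$ or
$\s{false}$ evaluates to that value. Otherwise we use only that $\A$ is a partial
combinatory algebra. Finite data are coded by numerals.

\begin{definition}
An \emph{assembly} is a set $X$ with a nonempty set $E(x)\subseteq\A$ of
\emph{realizers} for each $x\in X$. A function is \emph{tracked} if one program
sends all realizers of each argument to realizers of the result. An assembly is
\emph{modest} if distinct elements have no common realizer.
\end{definition}

Fix Grothendieck universes $\A\in V_0\in V_1\in\cdots$. An assembly has
\emph{level} $i$ if it lies in $V_i$. It has level $*$ if it is modest and
$E(x)=x$ for all $x$, and we put $*+1=0$. Every modest assembly is canonically
isomorphic to one of level $*$; we suppress this isomorphism.

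We also fix one choice function. Whenever $X$ is an assembly of some level and $e$
realizes an element of $X$, let $\s{ch}(X,e)$ be such an element. Thus $e$
realizes $\s{ch}(X,e)$.

\section{Cubical assemblies}

Let $\F$ be the category of the sets $[n]=\{0,\dots,n\}$ and \emph{all} functions
between them. It has finite products; we order $[m]\times[n]$ lexicographically.
A \emph{face} is a strictly increasing map. Every map factors uniquely as a
surjection followed by a face, and every surjection splits. We regard $q\in[n]$ as
a map $[0]\to[n]$.

\begin{definition}
A \emph{context} $\Gamma$ consists of assemblies $\Gamma[n]$ and functorial
restrictions $\gamma\mapsto\gamma f$, tracked jointly in $f$ and $\gamma$. A
\emph{pretype} $A$ over $\Gamma$ consists of assemblies $A(\gamma)$ of some common
level and functorial restrictions $A(\gamma)\to A(\gamma f)$, tracked jointly in
$f$, $\gamma$, and the argument. Maps and sections are natural and tracked jointly
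in $n$ and their arguments. A \emph{point} is an element at stage $[0]$.
\end{definition}

The interval $\I$ is the representable $\mathbf{y}[1]$, which is a Boolean algebra.
Since $\Gamma^\I[n]=\Gamma([n]\times[1])$, the functor $(-)^\I$ has a right
adjoint. Let $\Phi[n]$ be the set of sieves on $[n]$; a map into $\Phi$ is a
\emph{cofibration}. A sieve is determined by the images of its members, so it is a
finite datum with decidable membership. Cofibrations include the equations $r=r'$
in $\I$ and are computably closed under disjunction, dependent conjunction, and
$\forall x{:}\I$. We often argue in the internal language of this model.

\begin{definition}
A \emph{fibration} is a pretype $A$ over $\Gamma$ with operations
\[
\hcom_A^{r\rs r'}(M;\varphi\tu y.N)
\qquad\text{and}\qquad
\coe_{x.A(p\,x)}^{r\rs r'}(M)\quad(p:\I\to\Gamma),
\]
where $N\langle r/y\rangle=M$ on $\varphi$. Both equal $M$ when $r=r'$, and the
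first equals $N\langle r'/y\rangle$ on $\varphi$.
\end{definition}

Heterogeneous composition $\com$ is derived as in \cite{afh}. A \emph{proposition}
is a fibration with an element of $\s{isProp}(A):=(a,a'{:}A)\to\Path_A(a,a')$. An
\emph{extension operation} on a pretype extends each element given on a cofibration
to a total element. It makes the pretype a contractible fibration, since we may
extend the prescribed boundary of each composite or path.

\begin{lemma}[Alignment]\label{lem:align}
The operations of a fibration can be modified to agree with other operations
$\hcom'$ and $\coe'$ given on a cofibration $\psi$. For $\coe$ one may also use any
cofibration $\chi$ depending on $p$ and $r$.
\end{lemma}
\begin{proof}
Add the tube $\psi\tu y.\hcom'^{\,r\rs y}(M;\dots)$ to each $\hcom$. Replace $\coe$
by $\com^{r\rs r'}(M;\chi\tu y.\coe'^{\,r\rs y}(M))$, taking
$\chi=\forall x.\psi(p\,x)$ for the first claim.
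\end{proof}

We rely on the following known results. Presheaves in assemblies and their
universes are treated in \cite{uemura}. The Kan constructions are those of
\cite{abcfhl,lops}, which require only the properties of $\I$ and $\Phi$ just
listed. They use the single operation $\com$, and Lemma~\ref{lem:align} transfers
their boundary equations to our pair of operations.

\begin{theorem}[\cite{uemura,abcfhl,lops}]\label{thm:ambient}
Let $i\in\{*,0,1,\dots\}$.
\begin{enumerate}
\item Pretypes model extensional type theory, with $\s{void}$, $\bool$, and $\nat$
constant. Those of level $i$ are classified by a pretype $\mathcal V_i$ of level
$i+1$. Any dependent product of modest pretypes is modest.
\item Fibrations are closed under dependent function, dependent pair, and path
types. Their operations may be defined by the reduction formulas of
\cite[\S2]{afh}.
\item Given $B$, and $e:A\to B$ on $\varphi$, there is a pretype $\s{Glue}$ with a
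map $\s{unglue}$ to $B$, equal to $A$ and $e$ on $\varphi$. Its elements correspond
to pairs of $a:A$ on $\varphi$ and $b:B$ with $e\,a=b$ on $\varphi$. If $e$ is an
equivalence of fibrations, then $\s{Glue}$ is a fibration extending $A$ and
$\s{unglue}$ is an equivalence. This construction preserves level $i$.
\item Fibrations of level $i$ are classified by a univalent fibration
$\mathcal K_i$ of level $i+1$. The $\mathcal V_i$ and the $\mathcal K_i$ are
cumulative.
\end{enumerate}
\end{theorem}

Each construction below is given by a formula that commutes with substitution and
does not mention levels. Its tracker is obtained by reading the formula as a
program. We comment on trackers only where more is needed.

\section{Mathematical meaning explanations}\label{sec:meaning}

In this section we single out the fibrations that will interpret Kan types, and
show that a proposition among them is true as soon as it is realized.

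\subsection{Descent}

\begin{definition}
Let $R\Gamma[n]$ be the assembly of tracked families $\theta_f\in\Gamma[m]$, indexed
by all $f:[m]\to[n]$, such that $\theta_fd=\theta_{fd}$ for every \emph{face} $d$.
For $A$ over $\Gamma$, let $RA(\theta)$ consist of the tracked families
$a_f\in A(\theta_f)$ satisfying the same condition. Restriction is
$(\theta g)_f=\theta_{gf}$, and likewise for $RA$. Define the pretype $DA$ over
$\Gamma$ and the map $\eta:A\to DA$ by
\[
DA(\gamma)=RA\bigl((\gamma f)_f\bigr),\qquad \eta(a)_f=af.
\]
\end{definition}

The operation $D$ preserves levels and acts on maps componentwise. It does so in
every context, so it preserves homotopies. The map $\eta$ is natural.

\begin{lemma}\label{lem:Rfib}
If $A$ is a fibration, then so are $RA$ and $DA$.
\end{lemma}
\begin{proof}
We first describe the left adjoint of $R$. Let $L\Delta[n]$ consist of pairs
$[g,\delta]$ with $g:[n]\to[m]$ and $\delta\in\Delta[m]$, modulo
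$[dg,\delta]=[g,\delta d]$ for faces $d$. Each class has a unique representative
with $g$ surjective, which supplies its realizers. Put $[g,\delta]f=[gf,\delta]$ and
$\varepsilon[g,\delta]=\delta g$. Maps $\theta:\Delta\to R\Gamma$ correspond to maps
$\bar\theta:L\Delta\to\Gamma$ by
\[
\bar\theta[g,\delta]=\theta(\delta)_{\id}\,g,\qquad
\theta(\delta)_f=\bar\theta[\id,\delta f],
\]
and sections of $RA$ over $\theta$ correspond in the same way to sections of $A$
over $\bar\theta$. Define $\sigma:L\Delta\times\I\to L(\Delta\times\I)$ by
\[
\sigma([g,\delta],k)=[\langle g,k\rangle,(\delta\pi_1,\pi_2)].
\]
This is well defined because $d\times\id$ is a face whenever $d$ is. We have
$\varepsilon\sigma=\varepsilon\times\id$. For $c\in\{0,1\}$ the map
$\langle\id,c\rangle$ is a face, so $\sigma([g,\delta],c)=[g,(\delta,c)]$.

Now take $\theta:\Delta\times\I\to R\Gamma$, $r:\Delta\to\I$, and
$\varphi:\Delta\to\Phi$. Let $B\subseteq\Delta\times\I$ be the cofibration
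$\varphi\vee(x=r)$, and let $u$ be a section of $RA$ over $\theta|_B$. We must extend
$u$, or equivalently extend $\bar u$ from $LB$ to $L(\Delta\times\I)$. Since
surjections split, $LB=\varepsilon^{-1}B$, which is a cofibration. Put
\[
h(\delta,x,k)=\bigl(\delta,(k\wedge x)\vee(\neg k\wedge r\delta)\bigr),\qquad
H=Lh\circ\sigma:L(\Delta\times\I)\times\I\to L(\Delta\times\I).
\]
Then $H(z,1)=z$ and $\varepsilon H(z,k)=h(\varepsilon z,k)$. Hence $H(z,k)\in LB$
whenever $k=0$ or $z\in LB$. The required extension is
\[
z\mapsto\com^{0\rs1}_{k.A(\bar\theta H(z,k))}
\bigl(\bar uH(z,0);\ z\in LB\tu k.\bar uH(z,k)\bigr).
\]
It is natural in $\Delta$ and $\Gamma$, and evaluating it at $r'$ gives $\hcom$ and
$\coe$ for $RA$. Finally, $DA$ is a substitution instance of $RA$.
\end{proof}

A fibration $A$ is \emph{modal} if $\eta:A\to DA$ is an equivalence.

\begin{lemma}\label{lem:patch}
If $\eta_A$ has a left inverse up to homotopy, then $A$ is modal. For every fibration
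$A$ over $\Gamma$, the fibration $RA$ over $R\Gamma$ is modal.
\end{lemma}
\begin{proof}
An element of $DDA(\gamma)$ is a family $b_{f,g}\in A(\gamma fg)$, for $f:[m]\to[n]$
and $g:[l]\to[m]$, such that $b_{f,g}d=b_{f,gd}$ and $b_{fd,g}=b_{f,dg}$ for faces
$d$. We have $\eta_{DA}(a)_{f,g}=a_{fg}$ and $(D\eta_A)(a)_{f,g}=a_fg$.

These two maps are homotopic. Let $[l]+[m]$ be the ordinal sum and let
$w=[fg,f]:[l]+[m]\to[n]$. Given $k\in\I[n]$, let $s:[l]\to[l]+[m]$ send $j$ to
$\s{inl}(j)$ if $kfg(j)=0$, and to $\s{inr}(g(j))$ otherwise. Then $ws=fg$, and we
put $K(a,k)_{f,g}=a_ws$. This family lies in $DDA$ because $d+\id$ and $\id+d$ are
faces, and it is natural in $[n]$. Because $\s{inl}$ and $\s{inr}$ are faces, it is
$a_{fg}$ at $k=0$ and $a_fg$ at $k=1$.

If $p\eta_A\sim\id$, it follows that
$\eta_Ap=Dp\circ\eta_{DA}\sim Dp\circ D\eta_A\sim\id$. For the second claim,
$\mu(b)_f=b_{f,\id}$ defines a map $D(RA)\to RA$, since
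$b_{f,\id}d=b_{f,d}=b_{fd,\id}$ for faces $d$, and $\mu\eta=\id$.
\end{proof}

\begin{lemma}\label{lem:points}
Let $A$ be a modal proposition over $\Gamma$. A tracked function $s_0$ assigning an
element of $A(\gamma)$ to each point $\gamma$ determines a section of $A$, naturally
in $\Gamma$.
\end{lemma}
\begin{proof}
Let $P:\s{isProp}(A)$. By recursion on $n$ we define $s_n(\gamma)\in A(\gamma)$ for
$\gamma\in\Gamma[n]$, such that $s_n(\gamma)d=s_m(\gamma d)$ for each face
$d:[m]\to[n]$.

Let $n>0$ and let $\partial$ be the sieve of non-surjective maps into $[n]$. Factor
$g\in\partial$ as $de$ with $d:[m]\to[n]$ a face and $e$ surjective, and put
$u(g)=s_m(\gamma d)e$. This is natural in $g$. Indeed, if $et$ factors as $d'e'$, the
induction hypothesis gives $u(gt)=s_{m'}(\gamma dd')e'=s_m(\gamma d)d'e'=u(g)t$. So
$u$ is an element of $A(\gamma)$ on $\partial$.

Define $c:[n]\times[1]\to[n]$ by $c(q,0)=0$ and $c(q,1)=q$. Coercing the degeneracy of
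$s_0(\gamma0)$ along the line $\gamma c$ gives $b\in A(\gamma)$. Put
\[
s_n(\gamma)=\hcom^{0\rs1}\bigl(b;\ \partial\tu y.P(b,u)@y\bigr).
\]
Every face other than the identity lies in $\partial$, so the required equations
hold. The recursion is tracked uniformly in $n$. Thus
$\gamma\mapsto(s_m(\gamma f))_f$ is a section of $DA$, and we apply the inverse of
$\eta$.
\end{proof}

\subsection{Judgments}

Let $G$ be the assembly of nonempty subsets $S\subseteq\A$, with $E(S)=S$, regarded
as a constant pretype. It has level $0$. Over $G$, let $\sharp S$ be the modest
pretype whose elements at stage $[n]$ are the tuples in $S^{[n]}$, each realized by
itself.

This pretype is a proposition, with all structure defined one vertex at a time.
Coercion is the identity. At the vertex $q$, a composite takes the value of its tube
if $q\in\varphi$, and of its cap otherwise. The path from $a$ to $a'$ at $k$ takes
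the value $a_q$ if $k(q)=0$, and $a'_q$ otherwise.

\begin{definition}
A fibration $A$ is \emph{null} if, for all $S:G$, the constant-function map
$A\to(\sharp S\to A)$ is an equivalence. A \emph{sheaf} is a fibration with a
witness that it is modal and null.
\end{definition}

These witnesses form a proposition whose elements depend only on the pretype $A$.
The judgment $A\ \s{type}_{\s{pre}}$ will mean that $A$ is a pretype,
$A\ \s{type}_{\s{Kan}}$ that it is a sheaf, and $M\in A$ that $M$ is a section.
Equality judgments mean equality. Dimension names extend the context by $\I$, and
restrictions cut it down to a cofibration.

\subsection{Basic lemmas}

The next lemma is the source of resizing. In its hypothesis, the element produced
may depend on the realizer of $\gamma$.

\begin{lemma}[Realized propositions]\label{lem:real}
Let $A$ be a sheaf and a proposition over $\Gamma$. Suppose one program sends each
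realizer of each point $\gamma$ to a realizer of some element of $A(\gamma)$. Then
$A$ has a section. This section is independent of the program and natural in
$\Gamma$.
\end{lemma}
\begin{proof}
Let $\Gamma_0$ be the constant context on $\Gamma[0]$, which maps to $\Gamma$ by
degeneracy. Let $S_\gamma$ be the set of all realizers of elements of $A(\gamma)$. The
hypothesis says exactly that $\gamma\mapsto S_\gamma$ is a tracked map
$\Gamma_0\to G$.

The points of the extended context $\Gamma_0.\sharp S_\gamma$ are pairs $(\gamma,e)$
with $e\in S_\gamma$. The function $(\gamma,e)\mapsto\s{ch}(A(\gamma),e)$ is tracked by
the second projection. Lemma~\ref{lem:points} therefore gives a section of
$\sharp S_\gamma\to A$ over $\Gamma_0$. As $A$ is null, we obtain a section of $A$ over
$\Gamma_0$, and in particular a tracked function on the points of $\Gamma$. A second
use of Lemma~\ref{lem:points} gives a section over $\Gamma$. Each step is natural, and
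the given program served only as a tracker.
\end{proof}

Call a pretype \emph{discrete} if its fibers are subsets of one assembly,
$A(\gamma f)=A(\gamma)$, and its restrictions are identities. It is a fibration whose
two operations return $M$.

\begin{lemma}\label{lem:closure}
~\begin{enumerate}
\item A fibration equivalent to a sheaf is a sheaf.
\item If $B$ is a sheaf and $A$ is a fibration or $\I$, then $(a{:}A)\to B$ is a sheaf.
\item If $A$ is a sheaf, a fibration $B$ over $A$ is a sheaf if and only if
$(a{:}A)\times B$ is.
\item Path types of sheaves are sheaves.
\item Discrete pretypes and contractible fibrations are sheaves.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be $D$ or $\sharp S\to(-)$, with its unit $A\to FA$. Part (1) holds because the
unit is natural and $F$ preserves homotopies.

For (2), a product over $\I$ is a fibration because it is isomorphic to a sum of path
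types. Nullity follows by exchanging arguments. If $p$ inverts $\eta_B$, then
$u\mapsto\lambda a.p(D(\s{ev}_a)u)$ is a left inverse of $\eta$ up to homotopy, and
Lemma~\ref{lem:patch} applies.

For (3), we have $F((a{:}A)\times B)\cong(u{:}FA)\times B'(u)$ for a fibration $B'$.
If $F=D$, then $B'(u)$ is $RB$ at $(\gamma f,u_f)_f$. Otherwise it is
$(z{:}\sharp S)\to B(u\,z)$. The fiber of $B'$ at the unit of $a$ is $F(B\,a)$, and the
unit of the sum is the pair of units. A map of sums lying over an equivalence is an
equivalence exactly when it is one on each fiber.

For (4), apply (2) and (3) to
\[
((x{:}\I)\to A)\cong
\bigl((a_0,a_1){:}A\langle0/x\rangle\times A\langle1/x\rangle\bigr)
\times\Path_{x.A}(a_0,a_1).
\]

For (5), let $A$ be discrete and $a\in DA(\gamma)$. Then $a_f=a_{f(j)}$ for every $j$,
and any two vertices lie in the image of some $f$. So $a$ is constant and $\eta$ is an
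isomorphism. Likewise, any two points of $\mathbf y[n]\times\sharp S$ are joined by a
line, so every function $\sharp S\to A$ is constant. Its value is tracked by applying
it to the realizer of $S$, which is an element of $S$. Contractible fibrations are
equivalent to the discrete unit type.
\end{proof}

\section{Types}\label{sec:types}

We now verify the rules for each type former. The rules for pretypes, including
exact equality and the universes $\mathcal V_i$, follow from
Theorem~\ref{thm:ambient}. With Lemma~\ref{lem:closure}, so do the rules for Kan
function, pair, and path types and for $\s{void}$, $\bool$, and $\nat$.

\subsection{Univalence and composite types}

\begin{rul}[Kan type formation]\label{rul:glue}
Sheaves of each level are closed under the $\s V$ and $\s{fcom}$ types of \cite{afh},
with their boundary, introduction, elimination, and cubically stable reduction rules.
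\end{rul}
\begin{proof}
The $\s{Glue}$ of an equivalence of sheaves is a sheaf by Lemma~\ref{lem:closure}(1).
Sheaf witnesses form a proposition, so one $\hcom$ makes its witness agree with that
of $A$ on $\varphi$.

For $\s V_s(A,B,E)$, glue $E$ on $s=0$ and the identity on $s=1$ to $B$. For
$\s{fcom}^{r\rs r'}(A;\varphi\tu y.B)$, glue $\coe_{y.B}^{r'\rs r}$ on $\varphi$ and the
identity on $r=r'$ to $A$. The proof that this coercion is an equivalence is obtained
by coercing the proof for the identity from $r$ to $r'$, so the two branches agree.
Then $\s{Vin}$ and $\s{box}$ are pairing, and $\s{Vproj}$ and $\s{cap}$ are
$\s{unglue}$.

Two stable reductions remain, those of $\coe_{x.\s V_x}^{r\rs r'}(M)$ for $r=0$ and
$r=1$. Their right sides are well typed and equal $M$ when $r'=r$, by the calculations
of \cite[\S5.10]{afh}. Lemma~\ref{lem:align} imposes them on
$\chi=(\forall x.\,s=x)\wedge(r=0\vee r=1)$. We can impose the boundary equations at
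the same time, because $\chi$ is disjoint from $\forall x.(s=0\vee s=1)$.
\end{proof}

\subsection{Universes}

Let $\mathcal M_i$ and $\Sh_i$ be the sums, over $X:\mathcal K_i$, of the propositions
that $X$ is modal and that $X$ is a sheaf. Both are univalent because $\mathcal K_i$
is. We interpret $\U_i$ by $\Sh_i$, with $\s{fcom}$ as its composition and the identity
as its coercion.

\begin{rul}[Kan type formation]
For $i\in\{*,0,1,\dots\}$, $\Sh_i$ is a sheaf of level $i+1$. Moreover, $\Sh_*$ is
closed under products indexed by arbitrary fibrations.
\end{rul}
\begin{proof}
Let $\s{El}$ be the generic fibration over $\mathcal M_i$. By Lemmas~\ref{lem:Rfib}
and~\ref{lem:patch}, $R\,\s{El}$ is a modal fibration of level $i$ over
$R\mathcal M_i=D\mathcal M_i$. It is classified by a map
$p:D\mathcal M_i\to\mathcal M_i$, and $p(\eta X)$ has underlying type $DX\simeq X$. By
univalence $p\eta\sim\id$, so $\mathcal M_i$ is modal.

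The proof of Lemma~\ref{lem:closure} treats the two conditions separately, so it
applies to modal fibrations. For modal $X$, the proposition that $X$ is null is built
from $X$ by products, sums, and path types, and is therefore modal. Hence $\Sh_i$ is
modal.

For nullity, send $Y:\sharp S\to\Sh_i$ to $(z{:}\sharp S)\to Y\,z$, which is a sheaf of
level $i$. If $Y$ is constantly $X$, this product is equivalent to $X$ because $X$ is
null. Given any $z:\sharp S$, the type $\sharp S$ is contractible, so the product is
equivalent to $Y\,z$. By univalence we have inverted the constant-function map.

The last claim follows from Theorem~\ref{thm:ambient}(1) and
Lemma~\ref{lem:closure}(2).
\end{proof}

\subsection{Truncation and resizing}

Let $A$ be any fibration and $\gamma\in\Gamma[n]$. Consider the tuples
$(e_q)_{q\in[n]}$ in which $e_q$ realizes some element of $A(\gamma q)$. If there are
none, let $\tr A(\gamma)$ be empty. Otherwise let it have one element, realized by all
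of these tuples. Restriction is tracked by reindexing tuples.

\begin{rul}[Formation and introduction]
$\tr A$ is a sheaf of level $*$, any two of its elements are equal, and there is a map
$\s{in}:A\to\tr A$.
\end{rul}
\begin{proof}
All equations in $\tr A$ hold, so we need only supply trackers. For $\s{in}$, restrict
to each vertex. For $\hcom$, return the cap. For $\coe$ along
$p\in\Gamma([n]\times[1])$, apply to $e_q$ the tracker of coercion in $A$ along
$p(q,-)$ from $r(q)$ to $r'(q)$. A map $D\tr A\to\tr A$ is tracked by collecting the
components at the vertices. A map $(\sharp S\to\tr A)\to\tr A$ is tracked by applying the
function to the constant tuple on the realizer of $S$.
\end{proof}

\begin{rul}[Elimination]\label{rul:elim}
If $B$ is a sheaf, $P\in\s{isProp}(B)$, $F\in A\to B$, and $M\in\tr A$, then there is an
element $\s{elim}(P,F,M)\in B$, stable under substitution.
\end{rul}
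\begin{proof}
From a realizer of a point $\gamma$, the tracker of $M$ computes a realizer of some
element of $A(\gamma)$. The tracker of $F$ then computes a realizer of some element of
$B(\gamma)$. Apply Lemma~\ref{lem:real}.
\end{proof}

\begin{rul}[Resizing]
Every proposition $A\in\U_i$ is equivalent to $\tr A\in\U_*$. The type
$(X{:}\U_*)\times\s{isProp}(X)$ lies in $\U_0$ and is equivalent to
$(X{:}\U_i)\times\s{isProp}(X)$ for every $i$.
\end{rul}
\begin{proof}
The maps $\s{in}$ and $\s{elim}(P,\id,-)$ go back and forth between propositions, so
they are inverse equivalences. The second claim follows by univalence.
\end{proof}

\subsection{Circle}

We need a circle that is a sheaf. We use the $\Z$-torsors of Bezem, Buchholtz, Grayson,
and Shulman \cite{bbgs}, and then make the computation rules exact. Let $C$ be $\I$ with
its end points identified, so that a map out of $C$ is a point with a loop.

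\begin{lemma}\label{lem:circle}
Let $Y$ be a closed fibration and let $j:C\to Y$ be given by a point $y_0$ and a loop
$\omega$. Suppose $(y{:}Y)\to\tr{\Path(y_0,y)}$ is inhabited and $n\mapsto\omega^n$ is an
equivalence $\Z\to\Path(y_0,y_0)$. Then there are a contractible fibration $J$ over $Y$
and a map $\iota:C\to Y':=(y{:}Y)\times J(y)$ over $j$ with the following property. For
each sheaf $Z$ over $Y'$, every $m:(c{:}C)\to Z(\iota c)$ extends exactly along $\iota$,
naturally in the context.
\end{lemma}
\begin{proof}
We first show, following \cite{bbgs}, that restriction along $j$ is an equivalence on
the sections of any sheaf $Z$ over $Y$. Fix $a:Z(y_0)$ and a loop $\ell$ at $a$ over
$\omega$. Let $Q(y)$ be the type of triples consisting of $a':Z(y)$, a path $h(p)$ from
$a$ to $a'$ over each $p:\Path(y_0,y)$, and paths from $h(\omega\cdot p)$ to
$\ell\cdot h(p)$. This type is a sheaf. At $y_0$, induction on $\Z$ shows that the last two
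components are equivalent to the single path $h(\s{refl})$, so $Q(y_0)$ is contractible.
By Rule~\ref{rul:elim}, so is every $Q(y)$. Path induction on $p$ identifies the
contractible type $(y{:}Y)\to Q(y)$ with the fiber of restriction over $(a,\ell)$.

Now put
\[
J(y)=(\varphi{:}\Phi)\times\bigl(\varphi\to(c{:}C)\times\s{Eq}(j\,c,y)\bigr),
\qquad \iota c=(j\,c,\top,c).
\]
An element $(\varphi,w)$ given on $\psi$ extends to $(\psi\wedge\varphi,w)$. So $J$ is a
contractible fibration, and restriction along $\iota$ is also an equivalence. Given $m$,
we obtain a section $g$ and a path $H$ from $g\iota$ to $m$. If $z=(y,\varphi,w)$, then on
$\varphi$ we have $z=\iota c$, where $c$ is supplied by $w$. The extension is
$z\mapsto\hcom^{0\rs1}(g\,z;\varphi\tu x.(H@x)\,c)$.
\end{proof}

\begin{rul}[Circle]
There is a sheaf $\Circ$ of level $0$ satisfying the circle rules of \cite{afh}.
\end{rul}
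\begin{proof}
Let $\s{Tors}=(X{:}\U_*)\times(f{:}X\to X)\times\tr{\Path((\Z,\s{succ}),(X,f))}$, a sheaf of
level $0$. It is connected by definition. By univalence its loops at $(\Z,\s{succ})$ are
the bijections commuting with $\s{succ}$, that is, the powers of $\s{succ}$. Apply
Lemma~\ref{lem:circle}, and let $\Circ=\s{Tors}'$ with the identity as its coercion.
\end{proof}

\subsection{Choice principles}

Write $\exists a{:}A.B$ for $\tr{(a{:}A)\times B}$, and $=$ for path types.

\begin{theorem}\label{thm:choice}
The following hold in the model, for all sheaves $X$ and $B$.
\begin{enumerate}
\item Dependent choice: if $(x{:}X)\to\exists y{:}X.B(x,y)$ and $x_0:X$, then there exists
$f:\nat\to X$ with $f(0)=x_0$ and $(n{:}\nat)\to B(f(n),f(n+1))$.
\item Markov's principle: for $f:\nat\to\bool$, $\neg\neg\exists n.f(n)=\s{true}$ implies
$\exists n.f(n)=\s{true}$.
\item If $\A$ is replaced by Kleene's first algebra, Church's thesis: for every
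$f:\nat\to\nat$ there exists an index of a Turing machine computing $f$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:real}, it suffices to compute a realizer of some witness from a realizer
of a point of the context of hypotheses. A point of a product over $\nat$ is just a tracked
sequence of points.

For (1), suppose we have $x_n$ and a realizer $e_n$. The hypothesis computes a realizer of
some pair $(x_{n+1},b_n)$ with $b_n\in B(x_n,x_{n+1})$. Choose such a pair and continue. The
resulting sequences are tracked by this iteration. For (2), if $f$ were never $\s{true}$,
the existential would be empty at every stage, so its negation would have a point,
contradicting the hypothesis. Unbounded search therefore terminates. For (3), a realizer of
$f$ yields an index, and the terminating computations are found by running it.
\end{proof}

\section{Rules}\label{sec:rules}

We now specify $\T$, as a generalized algebraic theory. Terms carry full annotations and all
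subterms are well typed. Subsumption and cumulativity between the numbered universes are
explicit coercions that commute with the type formers.

\paragraph{Inherited rules}
$\T$ has the rules of \cite[\S6]{afh} other than the two untyped computation rules. In their
place it has typed equations for the cubically stable reductions of $\hcom$ and $\coe$ in
\cite[\S2]{afh}. These are the reductions at function, pair, and path types, at $\bool$ and
$\nat$, and at Kan universes, together with coercion in $\Circ$ and the two coercions in
$\s V$. The weak booleans are defined to be $\bool$, which satisfies their rules.

\paragraph{Dimensions}
Dimensions are Boolean combinations of dimension names. Cofibrations are built from
equations by finite conjunction and disjunction, and are equal when they entail each other.
An assumed equation holds judgmentally, and $0=1$ entails the empty disjunction. Terms and
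types may be defined, and equations proved, by cases on a disjunction, as in \cite{sa}. A
composition may have any cofibration as its shape.

\paragraph{Impredicative universe}
There is a Kan universe $\U_*\in\U_0$ with a coercion into $\U_0$. It has its own copies of
function, pair, path, $\s V$, and $\s{fcom}$ types and of $\s{void}$, $\bool$, and $\nat$. They
obey the usual rules, except that the domain of a function type may be any Kan type.

\paragraph{Truncation and resizing}
\begin{mathpar}
\inferrule{A\ \s{type}_{\s{Kan}}}{\tr A\in\U_*}
\and
\inferrule{M\in A}{\s{in}(M)\in\tr A}
\and
\inferrule{M\in\tr A\\ N\in\tr A}{M\doteq N\in\tr A}
\and
\inferrule{B\ \s{type}_{\s{Kan}}\\ P\in\s{isProp}(B)\\ F\in A\to B\\ M\in\tr A}
{\s{elim}(P,F,M)\in B}
\end{mathpar}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Sections~\ref{sec:meaning} and~\ref{sec:types} give a model of $\T$. For each operation
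symbol, the construction interpreting it provides a program that computes the trackers of
the result from the trackers of the arguments. Levels only bound the size of underlying
sets, so the same program serves at all numbered levels. The function $\s{ch}$ contributes
only a projection. Equal objects have the same trackers, so conversion and equality
reflection require no computation.

Replace each symbol of $M$ by its program. By induction the result tracks the section
denoted by $M$. Let $|M|$ be its application to the stage $0$ and a realizer of the unique
point of the empty context. If $M\in\bool$, then $|M|$ realizes $\s{true}$ or $\s{false}$, and
so evaluates to that value.
\end{proof}

By Theorem~\ref{thm:choice}, this part remains true when dependent choice and Markov's
principle are added to $\T$ as axioms.

\section{Derivability}

To prove part (2) we build a second model, whose objects are pieces of syntax equipped with
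computability structures in the first. We follow the gluing construction of \cite{chs,khs},
requiring the computability structures of Kan types to be sheaves.

\subsection{Closed terms}

Let $\Delta_n$ be the context of dimension names $x_0,\dots,x_n$, restricted by
$x_q\wedge x_{q'}=0$ for $q\neq q'$ and by $\bigvee_qx_q=1$. A map $f:[m]\to[n]$ acts by
$x_q:=\bigvee_{f(j)=q}x_j$. By finite Stone duality this is a functor on $\F$, which sends
$[0]$ to the empty context and $[n]\times[1]$ to $(\Delta_n,x)$, up to isomorphism. An
equation in $\Delta_n$ either is absurd or cuts out a face. Hence the dimensions and
cofibrations in $\Delta_n$ are $\I[n]$ and $\Phi[n]$; the first model shows that $\T$ makes no
further identifications. A term on $\varphi$ is a compatible family of terms on the faces in
$\varphi$.

For a context $\Gamma$ of $\T$, let $(\Tm\Gamma)[n]$ be the set of substitutions
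$\rho:\Delta_n\to\Gamma$. For a type $A$, let $(\Tm A)(\rho)$ be the set of terms of $A\rho$.
Both are taken modulo derivable equality and are realized by G\"odel numbers. If $A$ is Kan,
the syntactic $\hcom$ and $\coe$ make $\Tm A$ a fibration. It need not be a sheaf.

\begin{definition}
A \emph{glued context} is a context $\Gamma$ of $\T$ with a pretype $\Gamma\bu$ over
$\Tm\Gamma$; we work over their sum. A \emph{glued pretype} is a pretype $A$ of $\T$ with a
pretype $A\bu(a)$ over $a:\Tm A$. We write $\Tot A=(a{:}\Tm A)\times A\bu(a)$. A \emph{glued
term} is a term $M$ with a section $M\bu:A\bu(M)$. For a \emph{glued Kan type}, $A$ is Kan,
$A\bu$ is a sheaf, and we are given a \emph{lift}: a fibration structure on $\Tot A$ whose first
components are the syntactic operations.
\end{definition}

Dimensions and cofibrations carry no additional data. The elements of $\Tot A$ at stage $[n]$
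are the glued terms in $\Delta_n$, so a lift amounts to an interpretation of $\hcom_A$ and
$\coe_A$.

\begin{lemma}\label{lem:lift}
If $A$ is Kan and $A\bu$ is a sheaf, then a lift exists. It can be chosen to extend a partial
lift given on cofibrations $\psi$ and $\chi$ as in Lemma~\ref{lem:align}.
\end{lemma}
\begin{proof}
Let $v(y)$ be the syntactic composite or coercion from $r$ to $y$. As second component take
$\com^{r\rs r'}_{y.A\bu(v(y))}$ of the given second components. Add one tube, on $\psi$ or
$\chi$, given by the partial lift from $r$ to $y$.
\end{proof}

\subsection{Type formers}

\paragraph{Functions, pairs, paths, and data}
Put
\begin{align*}
((a{:}A)\to B)\bu(f)&=(a{:}\Tm A)\to(a\bu{:}A\bu(a))\to B\bu(f\,a),\\
((a{:}A)\times B)\bu(p)&=(a\bu{:}A\bu(\s{fst}\,p))\times B\bu(\s{snd}\,p),\\
\Path_{x.A}(M,N)\bu(p)&=\Path_{x.A\bu(p@x)}(M\bu,N\bu),\\
\s{Eq}_A(M,N)\bu(p)&=\s{Eq}(M\bu,N\bu),\\
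\nat\bu(t)&=\{k\in\mathbb N\mid t\doteq\overline k\},
\end{align*}
treat $\bool$ like $\nat$, and let $\s{void}\bu$ be empty. In the first four clauses,
introduction and elimination are those of the right side, so their equations hold. The
eliminator of $\nat$ is interpreted by recursion on $k$.

For Kan types, the first three clauses give sheaves by Lemma~\ref{lem:closure}, because $\Tm A$
is a fibration. For a line $y.N$ in $\nat$ or $\bool$, the term
$\hcom^{0\rs1}(N\langle0/y\rangle;0=0\tu y.N)$ is derivably equal to both end points. A term in
$\Delta_n$ is joined by a line to the degeneracy of each of its vertices, and so equals it.
Thus $\nat\bu$ and $\bool\bu$ are discrete, and hence sheaves. In all these cases we define the
lift by reading the reduction formulas in the glued model, which validates those reductions.

\begin{lemma}\label{lem:fibers}
A glued equivalence $e$ between Kan types $A$ and $B$ induces equivalences
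$\Tot A\to\Tot B$ and $e\bu_a:A\bu(a)\to B\bu(e\,a)$. If $B$ has a glued proof of $\s{isProp}(B)$,
then each $B\bu(b)$ is a proposition.
\end{lemma}
\begin{proof}
The rules interpreted so far give a glued inverse of $e$ and two glued homotopies. These show
that $e$ is an equivalence on both $\s{Tm}$ and $\s{Tot}$, and hence on fibers. Similarly $\Tm B$
and $\Tot B$ are propositions, and so are the fibers of the projection between them.
\end{proof}

\paragraph{Univalence and composite types}
Each $\s V$ or $\s{fcom}$ type is presented, as in Rule~\ref{rul:glue}, by a glued map $e:A\to B$
on a cofibration $\varphi$, and comes with a syntactic projection $\pi$ to $B$. Over a term $g$,
take the $\s{Glue}$ of
\[
e\bu_g:A\bu(g)\to B\bu(\pi g)\qquad\text{on }\varphi.
\]
This equals $A\bu(g)$ on $\varphi$, and pairing and $\s{unglue}$ interpret introduction and
elimination. In the Kan case it is a sheaf extending $A\bu$, by Lemma~\ref{lem:fibers} and the
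proof of Rule~\ref{rul:glue}. Lemma~\ref{lem:lift} gives a lift that agrees with the lift of $A$
on $\varphi$ and, for $\s V$, with the two reduction formulas on the cofibration $\chi$ of that
proof.

\paragraph{Universes}
For pretypes, put $(\U_i^{\s{pre}})\bu(X)=\Tm X\to\mathcal V_i$. For Kan types, put
\[
\U_i\bu(X)=(X\bu{:}\Tm X\to\Sh_i)\times\s{Lift}(X,X\bu).
\]
Here $\s{Lift}$ is the pretype whose sections are lifts. It is obtained from the right adjoint
of $(-)^\I$, just as the classifier of fibration structures is in \cite{lops}. By
Lemma~\ref{lem:lift} it has an extension operation, so it is a contractible fibration. Thus
$\U_i\bu$ is a sheaf of level $i+1$, and the glued terms of $\U_i$ are exactly the glued Kan types
of level $i$. The lift of $\U_i$ consists of the glued $\s{fcom}$ and the identity coercion.
Cumulativity is inclusion, and subsumption forgets structure. The type formers of $\U_*$ use the
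same clauses, each of which yields a modest family.

\paragraph{Truncation}
Put $\tr A\bu(t)=\tr{\Tot A}$. This is a sheaf of level $*$ whose elements are all equal. Its lift
comes from Lemma~\ref{lem:lift}, and $\s{in}(M)\bu=\s{in}(M,M\bu)$. Let $b=\s{elim}(P,F,M)$. Given
$(a,a\bu):\Tot A$, coerce $F\bu(a,a\bu):B\bu(F\,a)$ along the path $P(F\,a,b)$. This defines a map
$\Tot A\to B\bu(b)$. Its target is a sheaf, and is a proposition by Lemma~\ref{lem:fibers}.
Applying Rule~\ref{rul:elim} to $M\bu$ gives $b\bu$.

\paragraph{Circle}
The type $\s{Tors}$ and the proofs that it is connected with loop space $\Z$ use only rules already
interpreted. Now $\s{Tot}$ commutes with path types, preserves equivalences, and satisfies
$\Tot\Z\cong\Z$. With the clause for truncation, this shows that $\Tot\s{Tors}$ satisfies the
hypotheses of Lemma~\ref{lem:circle}.

In $\T$, circle elimination defines $f:\Circ\to\s{Tors}$ with $f(\s{loop}_x)\doteq\omega@x$. It is an
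equivalence, since the first half of the proof of Lemma~\ref{lem:circle}, carried out in $\T$,
gives $\s{Tors}$ the universal property of $\Circ$. Hence
\[
Y=(t{:}\Tm\Circ)\times\s{Tors}\bu(f\,t),\qquad j(x)=(\s{loop}_x,\omega\bu@x)
\]
also satisfy the hypotheses. Put $(\Circ)\bu(t)=(u{:}\s{Tors}\bu(f\,t))\times J(t,u)$. This is a sheaf
with $\Tot\Circ\cong Y'$, and $\iota$ interprets $\s{base}$ and $\s{loop}$. Its lift has the composition
of Lemma~\ref{lem:lift} and the identity coercion. For an elimination $N(t)$ with motive $A$, apply
Lemma~\ref{lem:circle} to the sheaf $A\bu(N(t))$ over $\Tot\Circ$. The extension is exact, so both
computation rules hold.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We have a model of $\T$ whose projection to the syntax preserves every operation. The syntax is
initial, so this projection has a section. A closed $M\in\bool$ therefore has an element
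$M\bu:\bool\bu(M)$. At stage $[0]$ this is a boolean $b$ for which $M\doteq b\in\bool$ is derivable.
Then $M$ denotes $b$ in the first model, so $|M|\Downarrow b$.
\end{proof}

The same proof shows that each closed term of $\nat$ is derivably equal to the numeral that its
program computes.

\section{Exact resizing}

In this section terms are the untyped programs of \cite{afh}. We show that exact resizing
reproduces Girard's paradox among the contractible types. The paradox proves nothing false there,
but it does not terminate. Abel and Coquand \cite{ac} found a related failure for impredicative
proof-irrelevant equality.

Let $\lambda{*}$ be the pure type system with $*:*$. It is confluent, satisfies subject reduction,
and has a closed term $H:\Pi X{:}{*}.X$ \cite{barendregt,hurkens}. Its presentations by untyped
conversion and by typed equality derive the same typings \cite{adams}.

\begin{lemma}\label{lem:loop}
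The term $HX$ has an infinite weak head reduction sequence.
\end{lemma}
\begin{proof}
By subject reduction it suffices to show that no weak head normal term has type $X$ in the context
$X:*$. The terms $*$, $X$, and $\Pi x{:}A.B$ have type $*$, and an abstraction has a product type. By
confluence neither kind of type is convertible to $X$. An application headed by $X$, $*$, or a product
is ill typed, since $*$ is not convertible to a product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
Any two contractible types are equivalent, so univalence makes $\s{Contr}$ contractible. Its retract
$R$ therefore has a closed contraction $k$. For $t\in R$, put $\s{El}(t)=\s{fst}(\s{out}\,t)$. Translate
$\lambda{*}$ by
\begin{gather*}
\sem x=x,\qquad \sem{\lambda x{:}A.t}=\lambda x.\sem t,\qquad \sem{t\,u}=\s{app}(\sem t,\sem u),\\
\sem *=\s{in}\langle R,k\rangle,\qquad
\sem{\Pi x{:}A.B}=\s{in}\bigl\langle(x{:}\s{El}\sem A)\to\s{El}\sem B,\ \pi\bigr\rangle,
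\end{gather*}
where, with $\kappa=\s{snd}(\s{out}\sem B)$, the contraction $\pi$ is
\[
\bigl\langle\lambda x.\s{fst}(\kappa),\
\lambda f.\lambda g.\langle y\rangle\lambda x.\,\s{snd}(\kappa)(f\,x)(g\,x)@y\bigr\rangle.
\]
The translation commutes with substitution. Since the retraction is exact,
\[
\s{El}\sem*\doteq R,\qquad \s{El}\sem{\Pi x{:}A.B}\doteq(x{:}\s{El}\sem A)\to\s{El}\sem B.
\]
Using these equations, each rule of $\lambda{*}$ with typed equality translates to a derivable rule.
Thus $t:A$ implies $\sem t\in\s{El}\sem A$ in the translated context.

Let $B=(b{:}\bool)\times\Path_\bool(\s{true},b)$, let $c$ be its contraction, and put
\[
M=\s{fst}\bigl(\sem{HX}[\s{in}\langle B,c\rangle/X]\bigr).
\]
Then $M\in\bool$. Each weak head step of $HX$ translates to one step of $M$. By Lemma~\ref{lem:loop} and
determinacy, $M$ diverges.
\end{proof}

\section{Future work}

\paragraph{Direct evaluation}
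We have not constructed a cubical type system in the sense of \cite{afh}, in which untranslated terms
are run. By Theorem~\ref{thm:nogo}, such a system cannot implement resizing by the stable reduction
$\s{out}(\s{in}\,M)\longmapsto M$. We do not know whether another reduction rule works, nor whether a
version of $\T$ without equality reflection can have both canonicity and normalization.

\paragraph{Extensions}
We have not proved part (2) of Theorem~\ref{thm:main} in the presence of the axioms of
Theorem~\ref{thm:choice}. Nor have we treated general higher inductive types, which we expect to require
extra constructors for the sheaf conditions, as in \cite{crs,su}.

\end{document}
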